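\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{thmnn}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\pE}{\widetilde{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\SoS}{\mathrm{SoS}}
\newcommand{\DPS}{\mathrm{DPS}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\vrad}{\mathrm{vrad}}
\newcommand{\wick}[1]{{:}#1{:}}

\title[Wick Pairings and Sums of Squares]{Wick Pairings and the Sum-of-Squares Hierarchy for Gaussian Tensors and Random Quantum States}
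\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a lower bound for the sum-of-squares relaxation of the maximum of a Gaussian tensor on the sphere. It holds at all degrees up to the dimension and matches the known upper bounds up to logarithmic factors. We also find, up to logarithmic factors, the first level of the Doherty--Parrilo--Spedalieri hierarchy that detects the entanglement of a random induced state.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Sums of squares have served as certificates of positivity since Hilbert. The work of Lasserre \cite{lasserre} and Parrilo \cite{parrilo} organized them into a hierarchy of semidefinite programs. This hierarchy is now a standard benchmark for problems with random input, notably tensor principal component analysis (see \cite{hss}, \cite{hkprss}). In quantum information theory it appears as the sequence of entanglement tests of Doherty, Parrilo and Spedalieri \cite{dps}. In both subjects one would like to know how fast the degree has to grow in order to reach a given accuracy.

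The relaxation can be described as follows. Let $T$ be a tensor of order $r\geq 3$ on $\R^n$ with independent standard Gaussian entries, and put
\[
T(x)=\sum_{i_1,\dots,i_r}T_{i_1\cdots i_r}\,x_{i_1}\cdots x_{i_r}.
\]
The maximum of $T(x)$ on the unit sphere is of order $\sqrt n$. A \emph{pseudo-expectation of degree $2k$} on the sphere is a linear functional $\pE$ on the polynomials of degree at most $2k$ such that $\pE[1]=1$, $\pE[f^2]\geq 0$, and $\pE$ vanishes on the multiples of $|x|^2-1$. We write $\SoS_{2k}(T)$ for the largest possible value of $\pE[T(x)]$. For example, in degree four the $n^2\times n^2$ matrix
\[
\big[\,\pE[x_ix_jx_px_q]\,\big]_{(i,j),(p,q)}
\]
must be positive. It must also be fixed by the partial transpose, and by every other permutation of its entries that comes from permuting the four indices.

The upper bounds of \cite{rrs} and \cite{bgl} for random tensors have the form
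\begin{equation}\label{eq:upper}
\SoS_{2k}(T)\leq \frac{n^{r/4}}{k^{(r-2)/4}}\,(\log n)^{O(1)}.
\end{equation}
The same tradeoff is attained by the spectral methods of \cite{wem} and \cite{kx}, and computations with low-degree polynomials predict that it is optimal (see \cite{kwb}). Lower bounds have been harder to obtain. Degree four is treated in \cite{hss}, and degree equal to the order of the tensor in \cite{bgl}. For growing degree, the best results that we know are those of \cite{hkprss} and \cite{pr}. They give the value $n^{r/4-\varepsilon}$ in degree $n^{c\varepsilon}$, for small $\varepsilon$ and an unspecified constant $c>0$. To our knowledge, whether the exponent of $k$ in \eqref{eq:upper} is the right one has remained open.

The corresponding question for quantum states concerns the \emph{induced state} $\rho=W/\Tr\,W$ on $\C^d\otimes\C^d$, where $W$ is a complex $d^2\times d^2$ Wishart matrix with $s$ degrees of freedom. Level $k$ of the hierarchy of \cite{dps} asks for an extension of $\rho$ to $\C^d\otimes\mathrm{Sym}^k(\C^d)$ whose partial transposes are all positive. For $k=1$ the threshold is $s\sim 4d^2$ \cite{aubrun}, while for separability it is $d^3$ up to logarithmic factors \cite{asy}. For fixed $k$, Lancien \cite{lancien} showed that $\rho$ typically has no symmetric extension if $s<(k-1)^2d^2/4k$, and she raised the question of the opposite direction in \cite[\S 9.2]{lancien}. We know of no earlier bound of the right order for the full test when $k$ grows with $d$.

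We answer both questions up to logarithmic factors (see Theorem \ref{thm:main} and Corollary \ref{cor:level}).

\begin{thmnn}
\begin{enumerate}
\item[(i)] For every $r\geq3$ there is $c>0$ such that, for all $r\leq k\leq n$, with probability at least $1-e^{-cn}$,
\[
\SoS_{2k}(T)\geq c\,\frac{n^{r/4}}{\big(k\log(en/k)\big)^{(r-2)/4}} .
\]
\item[(ii)] Let $0<\alpha<1$ and $s=\lceil d^{2+\alpha}\rceil$. With probability tending to one, the first level of the Doherty--Parrilo--Spedalieri hierarchy that detects the entanglement of $\rho$ lies between $d^\alpha/\log^6 d$ and $d^\alpha\log d$.
\end{enumerate}
\end{thmnn}

Thus, for every $0<\varepsilon<(r-2)/4$, certifying $T(x)\leq n^{r/4-\varepsilon}$ on the sphere requires degree $n^{4\varepsilon/(r-2)-o(1)}$, which is the degree given by \eqref{eq:upper}. We do not determine the exact powers of the logarithms.

Part of our argument resembles the method used by Mingo and Popa \cite{mp} for products of different entry permutations of one Wishart matrix. They expand over Wick pairings, so that each pairing contributes a power of the dimension. They then bound the exponent by exposing the factors one at a time, with a cost that depends on the number of pairs opened and closed at each step (\cite[Lemmata 2.1 and 5.1]{mp}). The blocks of a moment matrix are again entry permutations of the same arrays, and we apply a Wick expansion to the Taylor coefficients of the \emph{inverse} of the moment matrix. Positivity then follows by continuity, and no sharp estimate of an operator norm is needed for it.

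Our functional is the pseudo-calibrated one of Barak et al.\ \cite{barak}, and the triangular factorization in Lemma \ref{lemma:degree} is related to their factorization of moment matrices. Polynomial dependence on the dimension is exploited, in a different way, in \cite{cgtv}. Section \ref{sec:cuts} combines the relation between Toda flows and matrix factorizations \cite{symes} with commutator estimates familiar from spin systems (see \cite{bdl}).

The rest of the paper has four sections. Section \ref{sec:wick} sets up the Wick expansion and bounds its degree in $n$. Section \ref{sec:cuts} proves a deterministic estimate for its coefficients. Section \ref{sec:main} contains the main results, first for the sphere and then for extensions with positive partial transposes. Section \ref{sec:induced} passes from Gaussian matrices to induced states.

\section{Some results on Wick expansions of moment matrices}\label{sec:wick}

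We fix $r\geq 3$. The letters $c$ and $C$ denote positive constants that depend only on $r$ and may change from line to line. We write $[m]=\{1,\dots,m\}$, and for $\bi\in[n]^p$ we put $v_\bi=v_{i_1}\cdots v_{i_p}$. Let $\gamma$ be the standard Gaussian measure on $\R^n$. Let $\cP_k\subset L^2(\gamma)$ be the space of real polynomials of degree at most $k$, where $k\geq1$, and let $\Pi$ be the orthogonal projection onto it.

For fixed $v$, the variable $T(v)$ is Gaussian with variance $|v|^{2r}$. Its Wick powers are given by
\[
\sum_{m\geq0}\frac{t^m}{m!}\,\wick{T(v)^m}=\exp\Big(tT(v)-\frac{t^2}{2}|v|^{2r}\Big).
\]
Define random symmetric operators $M_m$ on $\cP_k$ by
\[
\langle f,M_mf'\rangle=\frac1{m!}\int f(v)f'(v)\,\wick{T(v)^m}\,d\gamma(v).
\]
Since $M_0=1$, the formal series $M(t)=\sum_m t^mM_m$ has an inverse $R(t)=\sum_m t^mR_m$. For $m\geq1$,
\begin{equation}\label{eq:R}
R_m=\sum_{J\geq1}(-1)^J\sum_{\substack{m_1+\dots+m_J=m\\ m_1,\dots,m_J\geq1}}M_{m_1}\cdots M_{m_J}.
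\end{equation}
We shall estimate the expected squares of the unnormalized Hilbert--Schmidt norms of $M_m$ and $R_m$.

\begin{defn}\label{def:network}
Let $V=[m]$ and $0\leq p,q\leq k$. Take $p$ left slots, $q$ right slots, and $r$ numbered slots at each vertex $x\in V$. A \emph{$(p,q)$-network} is a pair partition $\sigma$ of all these slots in which no two left slots and no two right slots are paired.

For $I\subseteq V$, let $\cut_\sigma(I)$ be the number of pairs of $\sigma$ with exactly one element in the set formed by the left slots and the slots of the vertices in $I$. In particular $\cut_\sigma(\emptyset)=p$ and $\cut_\sigma(V)=q$.

For a collection $\mu$ of disjoint pairs in $V$, put
\[
\chi(\sigma,\mu)=\sum(-1)^J .
\]
The sum runs over all chains $\emptyset=I_0\subsetneq I_1\subsetneq\dots\subsetneq I_J=V$ such that, for every $j\in[J]$, we have $\cut_\sigma(I_j)\leq k$ and $I_j\setminus I_{j-1}$ contains no pair of $\mu$.
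\end{defn}

Let $V'$ be a second copy of $V$, with its own slots. A pair partition $\pi$ of $V\sqcup V'$ determines a pair partition $\widehat\pi$ of the slots of both copies, as follows. For $\{x,y\}\in\pi$, the slots of $x$ are paired in order with those of $y$, and each left or right slot is paired with its copy. Given networks $\sigma$ on $V$ and $\sigma'$ on $V'$, let $\#(\pi,\sigma,\sigma')$ be the number of blocks of $\widehat\pi\vee(\sigma\sqcup\sigma')$. We write $\pi|_V$ for the set of pairs of $\pi$ contained in $V$.

\begin{lemma}\label{lemma:wick}
For all $m,n\geq1$,
\[
\E\|R_m\|_\HS^2=\frac1{(m!)^2}\sum_{p,q\leq k}\frac1{p!\,q!}\sum_{\pi,\sigma,\sigma'}\chi(\sigma,\pi|_V)\,\chi(\sigma',\pi|_{V'})\,n^{\#(\pi,\sigma,\sigma')},
\]
where $\sigma$ and $\sigma'$ are $(p,q)$-networks. The same formula holds for $M_m$ if $\chi(\sigma,\mu)$ is replaced by $1$ for $\mu=\emptyset$ and by $0$ otherwise.
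\end{lemma}

\begin{proof}
Multiplication by $v_i$ on $L^2(\gamma)$ is $\alpha_i+\alpha_i^*$, where $\alpha_i=\partial/\partial v_i$ and $[\alpha_i,\alpha_j^*]=\delta_{ij}$. For $\bi\in[n]^p$, let $e_\bi=\alpha^*_{i_1}\cdots\alpha_{i_p}^*1$ be the corresponding Hermite polynomial. For any operator $Y$ on $\cP_k$,
\[
\|Y\|_\HS^2=\sum_{p,q\leq k}\frac1{p!\,q!}\sum_{\bi\in[n]^p,\ \bj\in[n]^q}\langle e_\bi,Ye_\bj\rangle^2 .
\]

There are $m!/(m_1!\cdots m_J!)$ chains with $|I_j\setminus I_{j-1}|=m_j$. So \eqref{eq:R} expresses $m!\,R_m$ as a sum over all chains. Attach an index $\bi^x\in[n]^r$ to each $x\in V$. A chain then contributes to $m!\,\langle e_\bi,R_me_\bj\rangle$ the sum over these indices of
\[
(-1)^J\,\langle e_\bi,f_1\Pi f_2\cdots\Pi f_Je_\bj\rangle\prod_{j=1}^J\wick{\prod_{x\in I_j\setminus I_{j-1}}T_{\bi^x}}\ ,
\qquad f_j=\prod_{x\in I_j\setminus I_{j-1}}v_{\bi^x}.
\]

Expand every $v_i$ as $\alpha_i+\alpha_i^*$ and pair each annihilator with a creator on its right. The Hermite degree between $f_j$ and $f_{j+1}$ is the number of pairs passing over that position. Hence the inner product counts the networks $\sigma$ whose paired slots carry equal indices and which satisfy $\cut_\sigma(I_j)\leq k$ for all $j$.

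Now multiply two copies of this expression and take the expectation in $T$. By Wick's formula for Wick products (see \cite[Chapter 3]{janson}), we obtain a sum over the pair partitions $\pi$ of $V\sqcup V'$ having no pair inside a step of either chain. Each pair $\{x,y\}$ forces $\bi^x=\bi^y$. For given $\pi,\sigma,\sigma'$, the number of admissible choices of all indices, including $\bi$ and $\bj$, is $n^{\#(\pi,\sigma,\sigma')}$. Summing over the two chains gives the two factors $\chi$. For $M_m$, only the chain with $J=1$ occurs, and it has no sign.
\end{proof}

In particular, both expectations are polynomials in $n$. A single term of Lemma \ref{lemma:wick} may have an exponent close to $rm$. The next lemma shows that, apart from a correction independent of $m$, the upper half of the exponents cancels. It is an operator form of counting one factor at a time: each factor costs $n^{r/4}$, times a power of $n$ that telescopes.

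\begin{lemma}\label{lemma:degree}
The polynomials $\E\|M_m\|_\HS^2$ and $\E\|R_m\|_\HS^2$ have degree at most $\frac{rm}{2}+2k$ in $n$.
\end{lemma}

\begin{proof}
We fix $m$ and $k$ and let $n\to\infty$. We work on the polynomials in $(v,T)$, with the $L^2$ inner product of the product Gaussian measure. This space is graded by the Hermite degrees in $v$ and in $T$.

Call a sequence of operators, indexed by $n$, \emph{tame} if it has two properties. First, it changes both degrees by amounts bounded independently of $n$. Second, for each $j$, its norm on the polynomials of degree at most $j$ is bounded independently of $n$. Tame sequences form a $*$-algebra. The component of a tame sequence that changes the degree in $v$ by a given amount is again tame.

Write multiplication by $T_\bi$ as $A_\bi+A_\bi^*$, with $A_\bi=\partial/\partial T_\bi$, and put
\[
Z=n^{-r/4}\sum_{\bi\in[n]^r}A_\bi^*\,v_\bi .
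\]
A Wick product acts as the product of its factors with all creators moved to the left. So, regarding the $M_m$ as multiplication operators in $T$, we have the identity of formal series
\begin{equation}\label{eq:ZZ}
M(n^{-r/4}t)=\Pi\,e^{tZ}e^{tZ^*}\,\Pi .
\end{equation}

Let $g$ multiply the component of Hermite degree $j$ in $v$ by $n^{j/4}$. We claim that $\widehat Z=g^{-1}Zg$ is tame. Normal ordering writes $v_\bi$ as a sum of boundedly many terms, each with $a$ creators, $b$ annihilators and $u$ Kronecker symbols, where $a+b+2u=r$. Identify Hermite components with symmetric tensors. The corresponding part of $\sum_\bi A^*_\bi v_\bi$ then does three things:
\begin{itemize}
\item it moves $b$ tensor legs from the $v$-component to a new $T$-factor;
\item it inserts $a+u$ copies of the vector $\sum_i\delta_i\otimes\delta_i$, which has norm $\sqrt n$;
\item it symmetrizes, and multiplies by a number depending only on the degrees.
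\end{itemize}
On polynomials of bounded degree its norm is therefore $O(n^{(a+u)/2})$. Conjugation by $g$ multiplies it by $n^{-(a-b)/4}$. Since
\[
-\frac r4+\frac{a+u}{2}-\frac{a-b}{4}=0,
\]
the claim follows.

Next, factor $e^{t\widehat Z}=L(t)U(t)$ with $L_0=U_0=1$, by the recursion
\[
L_j+U_j=\frac{\widehat Z^{\,j}}{j!}-\sum_{0<i<j}L_iU_{j-i}.
\]
Here $U_j$ collects the components of the right side that lower the degree in $v$, and $L_j$ collects the others. All these coefficients are tame. So are the coefficients of $\widetilde U=gUg^{-1}$, because this conjugation multiplies a lowering component by a negative power of $n$.

We have $e^{tZ}=gLg^{-1}\widetilde U$ and $\Pi L=\Pi L\Pi$. Put $L_\Pi=\Pi L\Pi$ and $N=\Pi\widetilde U\widetilde U^*\Pi$, with adjoints taken coefficientwise. Then \eqref{eq:ZZ} becomes
\[
M(n^{-r/4}t)=(g\,L_\Pi\,g^{-1})\;N\;(g^{-1}L_\Pi^*\,g).
\]
On the range of $\Pi$, the series $L_\Pi$, $N$ and $L_\Pi^*$ have constant term $1$ and tame coefficients. Hence so do their inverses. On that range we also have $\|g\|\leq n^{k/4}$ and $\|g^{-1}\|\leq1$.

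It follows that each coefficient of $M(n^{-r/4}t)$ and of $R(n^{-r/4}t)$ is $n^{k/2}$ times a tame operator. Apply it to a unit vector $f\in\cP_k$, constant in $T$. This gives
\[
\E\|M_mf\|^2+\E\|R_mf\|^2=O(n^{rm/2+k}),
\]
uniformly in $f$. Summing over an orthonormal basis of $\cP_k$, which has $O(n^k)$ elements, completes the proof.
\end{proof}

\section{A result on cuts in graphs of bounded degree}\label{sec:cuts}

The number of chains in Definition \ref{def:network} grows like $m!$. Their signed sum is only exponentially large.

\begin{thm}\label{thm:chi}
For every network $\sigma$ on $m$ vertices, every $\mu$ and every $k$, we have $|\chi(\sigma,\mu)|\leq C^m$.
\end{thm}

\begin{proof}
Consider $(\C^2)^{\otimes V}$ with its orthonormal basis $|I\rangle$, $I\subseteq V$. Let $\partial_x$ send $|I\rangle$ to $|I\setminus\{x\}\rangle$ if $x\in I$, and to $0$ otherwise. These operators commute, and $\partial_x^2=0$. For a small $\theta>0$, to be chosen below, put
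\[
H=\theta\sum_{x\in V}\partial_x-\theta^2\sum_{\{x,y\}\in\mu}\partial_x\partial_y .
\]
Then $e^H$ is the product of the factors $1+\theta\partial_x+\theta\partial_y$ over the pairs of $\mu$ and the factors $1+\theta\partial_x$ over the remaining vertices. So $\langle I|e^H|I'\rangle$ equals $\theta^{|I'\setminus I|}$ if $I\subseteq I'$ and $I'\setminus I$ contains no pair of $\mu$. It is zero otherwise.

Let $P$ be the projection onto the span of the $|I\rangle$ with $\cut_\sigma(I)\leq k$. Since $P(e^H-1)P$ is nilpotent, the geometric series gives
\begin{equation}\label{eq:chi}
\theta^m\chi(\sigma,\mu)=\langle\emptyset|\,(Pe^HP)^{-1}\,|V\rangle ,
\end{equation}
the inverse being taken on the range of $P$. We shall bound this inverse by factoring $e^H$.

By a \emph{term} we mean an operator together with a nonempty set $S\subseteq V$, its support, such that the operator acts only on the tensor factors in $S$ and changes $\cut_\sigma$ by a fixed integer. The commutator of two terms is zero if their supports are disjoint. Otherwise it is a term supported on the union. For an operator presented as a sum of terms $O$, define its \emph{local norm} as
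\[
\max_{x\in V}\ \sum_{O:\ x\in\mathrm{supp}\,O}\|O\| .
\]

Each vertex has at most $r$ neighbours in $\sigma$. The change of $\cut_\sigma$ caused by removing $x$ depends only on which neighbours of $x$ are present. Splitting $\partial_x$ and $\partial_x\partial_y$ according to this change presents $H$ as a sum of terms. Their supports have size at most $\omega=2r+2$, and the local norm is $\eta_1\leq C\theta$. Choose $\theta$, depending only on $r$, so that $\eta_1\leq1/(32\omega)$.

For a sum of terms $X$, let $X^+$ be the sum of those that do not decrease $\cut_\sigma$, and let $X^-=X-X^+$. We solve the equation
\[
X'=[X,X^+],\qquad X(0)=H,
\]
by the series $X(t)=\sum_{j\geq1}t^{j-1}X_j$. Thus $X_1=H$ and
\[
(j-1)X_j=\sum_{a+b=j}[X_a,X_b^+] .
\]
By induction, $X_j$ is a sum of terms with supports of size at most $\omega j$. Let $\eta_j$ be its local norm.

A term of $X_a$ meets terms of $X_b$ of total norm at most $\omega a\eta_b$, and the same holds with $a$ and $b$ exchanged. So the local norm of $[X_a,X_b^+]$ is at most $2\omega(a+b)\eta_a\eta_b$. Hence
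\[
\eta_j\leq4\omega\sum_{a+b=j}\eta_a\eta_b\qquad(j\geq2).
\]
Comparison with the Catalan recursion gives $\eta_j\leq(16\omega\eta_1)^{j-1}\eta_1\leq2^{1-j}\eta_1$. The series therefore converges for $|t|<2$, and
\begin{equation}\label{eq:Xbound}
\|X^+(t)\|+\|X^-(t)\|\leq m\sum_j\eta_j\leq m\qquad(0\leq t\leq1).
\end{equation}

Define $L(t)$ and $U(t)$ by $L'=LX^+$, $U'=X^-U$ and $L(0)=U(0)=1$. The derivative of $LXL^{-1}$ is zero, so $LX=HL$. Consequently $(LU)'=LXU=HLU$, and $e^H=L(1)U(1)$.

The operators $L^{\pm1}$ never decrease $\cut_\sigma$, and the operators $U^{\pm1}$ never increase it. Thus $PL^{\pm1}=PL^{\pm1}P$ and $U^{\pm1}P=PU^{\pm1}P$. It follows that
\[
(Pe^HP)^{-1}=\big(PU(1)^{-1}P\big)\big(PL(1)^{-1}P\big).
\]
By \eqref{eq:Xbound} and Gronwall's inequality, this operator has norm at most $e^m$. Now \eqref{eq:chi} gives $|\chi(\sigma,\mu)|\leq(e/\theta)^m$.
\end{proof}

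Together with Lemma \ref{lemma:degree}, this allows us to compare dimension $n$ with dimension $k+m$, where a crude count suffices.

\begin{cor}\label{cor:moments}
If $m\geq1$ and $k+m\leq n$, then
\[
\E\|M_m\|_\HS^2+\E\|R_m\|_\HS^2\leq\Big(\frac{Cn}{k}\Big)^{2k}\Big(Cn^{r/2}(k+m)^{r/2-1}\Big)^m .
\]
\end{cor}

\begin{proof}
If $\tau$ is a fixed pair partition of $2N$ points, then
\[
\sum_{\tau'}z^{\#(\tau\vee\tau')}=z(z+2)\cdots(z+2N-2),
\]
where $\tau'$ runs over all pair partitions and $\#$ counts blocks. In Lemma \ref{lemma:wick}, bound the factors $\chi$ by Theorem \ref{thm:chi}, and let $\sigma\sqcup\sigma'$ run over all pair partitions of the slots. We see that the coefficients of our two polynomials are bounded in absolute value by those of
\[
Q(z)=C^m\,\frac{(2m-1)!!}{(m!)^2}\sum_{p,q\leq k}\frac1{p!\,q!}\prod_{j=0}^{rm+p+q-1}(z+2j).
\]

Put $n_0=k+m$. At $z=n_0$, every factor in the product is at most $y=(2r+1)n_0$. Also $(2m-1)!!\leq2^mm!$ and $1/m!\leq e^{n_0}n_0^{-m}$. Hence
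\[
Q(n_0)\leq C^m\,2^me^{n_0}n_0^{-m}\;y^{rm}e^{2y}\leq C^{k+m}\,n_0^{(r-1)m}.
\]
Since $n\geq n_0$, Lemma \ref{lemma:degree} shows that each polynomial, evaluated at $n$, is at most $(n/n_0)^{rm/2+2k}Q(n_0)$. The conclusion follows because $n_0\geq k$.
\end{proof}

\section{Main results on the sum-of-squares hierarchy}\label{sec:main}

\subsection{Gaussian tensors}

For $1\leq k\leq n$, put
\[
\ell=k\log(en/k).
\]
Note that $\max\{k,\log(en)\}\leq\ell\leq n$. Given an integer $D$ and $\beta>0$, define a random linear functional on $\cP_{2k}$ by
\begin{equation}\label{eq:pE}
\pE[f]=\sum_{m=0}^D\frac{\beta^m}{m!}\int f(v)\,\wick{T(v)^m}\,d\gamma(v).
\end{equation}
For $f\in\cP_k$ we have $\pE[f^2]=\langle f,\mathsf Mf\rangle$, where $\mathsf M=\sum_{m\leq D}\beta^mM_m$.

\begin{lemma}\label{lemma:positive}
There are constants $A,c_0>0$, depending only on $r$, with the following property. If $k\leq D\leq n/2$ and $\beta=c_0\,n^{-r/4}D^{-(r-2)/4}$, then
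\[
\big(\E\|\mathsf M\|^2\big)^{1/2}\leq2e^{A\ell}
\qquad\text{and}\qquad
\Prob(\mathsf M\text{ is not positive definite})\leq Ce^{2A\ell-D}.
\]
\end{lemma}

\begin{proof}
For $m\leq D$ we have $k+m\leq2D\leq n$. By Corollary \ref{cor:moments}, we can choose $c_0$ and $A$ so that the $L^2$ norms of $\beta^m\|M_m\|$ and $\beta^m\|R_m\|$ are at most $e^{A\ell}4^{-m}$ for $0\leq m\leq D$. This gives the first estimate.

Let $M^{\leq D}(t)$ and $R^{\leq D}(t)$ be the series truncated at degree $D$. Their product is $1$ plus terms of degree greater than $D$. So for all $t\in[0,\beta]$,
\[
\|M^{\leq D}(t)R^{\leq D}(t)-1\|\leq\Delta:=\sum_{\substack{m,m'\leq D\\ m+m'>D}}\beta^{m+m'}\|M_m\|\,\|R_{m'}\| .
\]
By the Cauchy--Schwarz inequality,
\[
\E\Delta\leq e^{2A\ell}\sum_{j>D}(j+1)4^{-j}\leq Ce^{2A\ell-D}.
\]
If $\Delta<1$, the symmetric operator $M^{\leq D}(t)$ is invertible for every $t\in[0,\beta]$. It is the identity at $t=0$, so by continuity it is positive definite at $t=\beta$. Markov's inequality finishes the proof.
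\end{proof}

The functional \eqref{eq:pE} is not normalized and satisfies no constraints. The next lemma converts it into a lower bound, and will be used twice. For a bounded set $\cK$ in a Euclidean space, write $h_\cK(G)=\sup_{y\in\cK}\langle G,y\rangle$.

\begin{lemma}\label{lemma:transfer}
There is $c_1>0$ such that the following holds when $\ell\leq c_1n$. Let $\cK$ be a subset of the unit ball of a Euclidean space of dimension at most $(2n)^r$. Suppose that:
\begin{enumerate}
\item[(i)] $w$ is a sum of squares of elements of $\cP_k$, and $\int w\,d\gamma=1$;
\item[(ii)] $F$ is a polynomial map of degree at most $2k$ from $\R^n$ to that space;
\item[(iii)] $\phi(F)/\phi(w)\in\cK$ for every linear functional $\phi$ on $\cP_{2k}$ which is strictly positive on the nonzero squares;
\item[(iv)] $G$ is a centered Gaussian vector in that space, with covariance at most the identity, and $G$ is jointly Gaussian with $T$;
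\item[(v)] the number $\kappa=\int\E\big[T(v)\langle G,F(v)\rangle\big]\,d\gamma(v)$ is nonnegative.
\end{enumerate}
Then
\[
\E\,h_\cK(G)\geq c\,\kappa\,n^{-r/4}\ell^{-(r-2)/4}-C\sqrt\ell .
\]
\end{lemma}

\begin{proof}
Take $D=\lceil B\ell\rceil$, where $B\geq1$ is a constant chosen below, and then take $c_1$ so small that $D\leq n/2$. Let $\beta$ be as in Lemma \ref{lemma:positive}. Wick powers of order $m\geq1$ have mean zero, and those of order $m\neq1$ are orthogonal to the coordinates of $G$. Hence
\begin{equation}\label{eq:means}
\E\,\pE[w]=1,\qquad\E\,\langle G,\pE[F]\rangle=\beta\kappa .
\end{equation}

By (i), $|\pE[w]|\leq\|\mathsf M\|$. For $\tau>\|\mathsf M\|$, hypothesis (iii) applies both to $\gamma$ and to $\pE+\tau\gamma$. Subtracting gives $|\pE[F]|\leq\|\mathsf M\|+2\tau$, and therefore $|\pE[F]|\leq3\|\mathsf M\|$.

Put $\lambda=\E\,h_\cK(G)+\sqrt{2D}$, so that $0\leq\lambda\leq Cn^{r/2}$. Let $\Omega$ be the event that $\mathsf M$ is positive definite and $h_\cK(G)\leq\lambda$. The function $h_\cK$ is $1$-Lipschitz. By Gaussian concentration and Lemma \ref{lemma:positive}, we have $\Prob(\Omega^c)\leq Ce^{2A\ell-D}$.

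On $\Omega$, hypothesis (iii) gives $\langle G,\pE[F]\rangle\leq\lambda\pE[w]$. By \eqref{eq:means} and H\"older's inequality with exponents $4,2,4$,
\[
\beta\kappa-\lambda\leq\E\big[(3|G|+\lambda)\,\|\mathsf M\|\,1_{\Omega^c}\big]\leq Cn^{r/2}\,e^{A\ell}\,e^{(2A\ell-D)/4}.
\]
Since $\ell\geq\log(en)$, we can choose $B$, depending only on $r$, so that the right side is at most $1$. Thus $\E\,h_\cK(G)\geq\beta\kappa-\sqrt{2D}-1$.
\end{proof}

\begin{thm}\label{thm:main}
For $r\leq k\leq n$, with probability at least $1-e^{-cn}$,
\[
\SoS_{2k}(T)\geq c\,\frac{n^{r/4}}{\big(k\log(en/k)\big)^{(r-2)/4}} .
\]
\end{thm}

\begin{proof}
Let $\cK$ be the set of tensors $\phi(x^{\otimes r})$, where $\phi$ is a pseudo-expectation of degree $2k$ on the sphere. Then $\SoS_{2k}(T)=h_\cK(T)$. Since $k\geq r$, we have
\[
\sum_\bi\phi(x_\bi)^2\leq\sum_\bi\phi(x_\bi^2)=1,
\]
so $\cK$ lies in the unit ball. Moreover $n^{r/4}\ell^{-(r-2)/4}\geq\sqrt n$. By Gaussian concentration it is thus enough to prove
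\begin{equation}\label{eq:goal}
\E\,h_\cK(T)\geq c\,n^{r/4}\ell^{-(r-2)/4}.
\end{equation}

Suppose first that $\ell\leq c_2n$, for a sufficiently small constant $c_2$. Put $n'=n-1$, and let $T'$ be the restriction of $T$ to $\R^{n'}$. The inverse stereographic projection
\[
\psi(v)=\frac{\big(2\sqrt{n'}\,v,\ n'-|v|^2\big)}{n'+|v|^2}
\]
maps $\R^{n'}$ into the unit sphere of $\R^n$. Let $w$ be the multiple of $(n'+|v|^2)^{2k}$ with integral one, and let $F=w\,\psi^{\otimes r}$.

If $f$ has degree at most $2k$, then $w\cdot(f\circ\psi)$ is a polynomial of degree at most $4k$. It is a square if $f$ is a square, and it is zero if $f$ is a multiple of $|x|^2-1$. So if $\phi$ is strictly positive on the nonzero squares in $\cP_{4k}$, the functional $f\mapsto\phi(w\cdot(f\circ\psi))/\phi(w)$ is a pseudo-expectation of degree $2k$ on the sphere.

We may therefore apply Lemma \ref{lemma:transfer} with $n'$, $2k$ and $T'$ in place of $n$, $k$ and $T$, and with $G=T$. The parameter $\ell$ is replaced by a number at most $2\ell$. We have
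\[
\kappa=\int w(v)\left(\frac{2\sqrt{n'}\,|v|^2}{n'+|v|^2}\right)^{r}d\gamma(v).
\]
Both factors increase with $|v|$, so they are positively correlated. The second is at least $(2\sqrt{n'}/3)^r$ when $|v|^2\geq n'/2$. Hence $\kappa\geq cn^{r/2}$, and
\[
\E\,h_\cK(T)\geq\sqrt\ell\,\big(c\,(n/\ell)^{r/4}-C\big).
\]
This implies \eqref{eq:goal} if $c_2$ is small enough.

If $\ell>c_2n$, it suffices to show that $\E\max_{|x|=1}T(x)\geq c\sqrt n$. Let $u=(T_{j1\cdots1})_{2\leq j\leq n}$ and $x=(1,u/|u|)/\sqrt2$. The other entries of $T$ are independent of $u$ and centered. Thus $\E\,T(x)=2^{-r/2}\E|u|\geq c\sqrt n$.
\end{proof}

\subsection{Extensions with positive partial transposes}

From now on $r=4$. Let $\DPS_k$ be the set of states on $\C^d\otimes\C^d$ that are marginals of a state on $\C^d\otimes(\C^d)^{\otimes k}$ with two properties: it is supported on $\C^d\otimes\mathrm{Sym}^k(\C^d)$, and its partial transpose with respect to every set of tensor factors is positive. These sets are compact and convex. They decrease with $k$ and contain the separable states.

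Let $G$ be the standard Gaussian vector in the Hermitian $d^2\times d^2$ matrices, for the Hilbert--Schmidt inner product. Let $\cE$ be the subspace on which both partial traces vanish. We write $G_0$ and $G_\cE$ for the projections of $G$ onto the traceless matrices and onto $\cE$.

\begin{thm}\label{thm:dps}
For all large $d$ and $1\leq k\leq d/\log d$,
\[
\frac{c\,d}{\sqrt{k\log(ed/k)}}\leq\E\,h_{\DPS_k}(G_\cE)\leq\E\,h_{\DPS_k}(G_0)\leq\E\,h_{\DPS_k}(G)\leq\frac{C\,d}{\sqrt k}.
\]
\end{thm}

\begin{proof}
The two middle inequalities follow from Jensen's inequality.

For the lower bound, put $n=4d$ and write $v=(a,b)\in\C^d\oplus\C^d$. Let
\[
w=\frac{|a|^2|b|^{2k}}{z},\qquad F=\frac{|b|^{2k-2}\,aa^*\otimes bb^*}{z},\qquad z=\int|a|^2|b|^{2k}\,d\gamma .
\]
Suppose that $\phi$ is strictly positive on the nonzero squares in $\cP_{2k+2}$, and extend it complex linearly. The matrix $\phi\big(aa^*\otimes(bb^*)^{\otimes k}\big)$ is supported on $\C^d\otimes\mathrm{Sym}^k(\C^d)$. A partial transpose only replaces some of the vectors by their complex conjugates. So the quadratic form of every partial transpose takes values $\phi(|f|^2)\geq0$, with $\deg f\leq k+1$. Hence $\phi(F)/\phi(w)\in\DPS_k$.

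We now couple $G$ with $T$. A Hermitian $d\times d$ matrix $Y$ defines a real symmetric $2d\times2d$ matrix $Y_\R$ with the same quadratic form, and $\|Y_\R\|_\HS=\sqrt2\,\|Y\|_\HS$. Define $\iota(Y\otimes Y')=\frac12Y_\R\otimes Y'_\R$, with the first two legs in the coordinates of $a$ and the last two in those of $b$. This extends to an isometry $\iota$ from the Hermitian $d^2\times d^2$ matrices into $(\R^n)^{\otimes4}$, and
\[
\iota^*(v^{\otimes4})=\tfrac12\,aa^*\otimes bb^*.
\]
We may therefore take $G=\iota^*T$.

The projection of $aa^*\otimes bb^*$ onto $\cE$ has squared norm $(1-1/d)^2|a|^4|b|^4$. So Lemma \ref{lemma:transfer}, with $k+1$ in place of $k$ and with the vector $G_\cE$, applies with
\[
\kappa=\frac{(1-1/d)^2}{2z}\int|a|^4|b|^{2k+2}\,d\gamma=\frac{(1-1/d)^2}{2}(2d+2)(2d+2k)\geq\frac{d^2}{2}.
\]
Here $\ell\leq Ck\log(ed/k)=o(d)$. The lemma gives the bound $cd/\sqrt\ell-C\sqrt\ell$, which proves the first inequality.

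For the upper bound, let $G_j$ denote $G$ acting on the first factor and on the $j$th of the other $k$ factors. The symmetry of the extension gives $h_{\DPS_k}(G)\leq\frac1k\|\sum_jG_j\|$.

We use an inequality of Haagerup and Thorbj{\o}rnsen (\cite[Theorem 3.3]{ht}; see also \cite{pisier}). If the $Y_i$ are independent $d\times d$ matrices with independent standard complex Gaussian entries, and the $J_i$ are fixed $N\times N$ matrices, then
\[
\E\Big\|\sum_iY_i\otimes J_i\Big\|\leq C\big(\sqrt d+\sqrt{\log N}\big)\max\Big\{\Big\|\sum_iJ_i^*J_i\Big\|,\Big\|\sum_iJ_iJ_i^*\Big\|\Big\}^{1/2}.
\]
In law, $\sum_jG_j$ is $\sqrt2$ times the Hermitian part of $\sum_{p,q\in[d]}Y_{pq}\otimes J_{pq}$. Here $J_{pq}$ is the sum of the $k$ copies of the matrix unit $E_{pq}$ acting on $(\C^d)^{\otimes k}$. Both $\sum J_{pq}^*J_{pq}$ and $\sum J_{pq}J_{pq}^*$ equal $kd$ plus a sum of $k(k-1)$ flips, so their norms are at most $2kd$. Since $\log N=k\log d\leq d$, we obtain $\E\|\sum_jG_j\|\leq Cd\sqrt k$.
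\end{proof}

\section{Convexity estimates and random induced states}\label{sec:induced}

To pass from Theorem \ref{thm:dps} to membership in $\DPS_k$, we follow the convexity argument of Aubrun, Szarek and Ye \cite{asy}. Throughout this section $d$ is large and $1\leq k\leq d/\log d$. Put
\[
\cK=\DPS_k-d^{-2}I,
\]
a convex body in the space of traceless Hermitian matrices. This space has dimension $\nu=d^4-1$. We write $\|\cdot\|_\cK$ for the gauge of $\cK$, and $\vrad$ for the radius of the Euclidean ball having the same volume as a given body.

We need the following results on convex bodies $\cL$ in this space. The first three are classical (see \cite[Chapters 4 and 7]{as}).
\begin{enumerate}
\item[(a)] If $0$ is an interior point of $\cL$, then
\[
\frac{c\sqrt\nu}{\E\|G_0\|_\cL}\leq\vrad(\cL)\leq\frac{C\,\E\,h_\cL(G_0)}{\sqrt\nu}.
\]
\item[(b)] If $\cL$ has centroid $0$, then $\vrad(\cL-\cL)\leq8\,\vrad(\cL\cap-\cL)$. This combines the Rogers--Shephard and Milman--Pajor inequalities.
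\item[(c)] If $\cL=-\cL$, there is a positive definite operator $S$, commuting with every orthogonal map that preserves $\cL$, such that
\[
\E\|SG_0\|_\cL\cdot\E\,h_\cL(S^{-1}G_0)\leq C\nu\log\nu .
\]
This is the $MM^*$ estimate.
\item[(d)] If $0$ is an interior point of $\cL$, and $\rho$ is the induced state with $s\geq d^2$, then by \cite[Proposition 3.1]{asy}
\[
\E\|\rho-d^{-2}I\|_\cL\leq\frac{C}{d^2\sqrt s}\,\E\|G_0\|_\cL .
\]
\end{enumerate}

\begin{lemma}\label{lemma:gauge}
We have $\E\|G_0\|_\cK\leq C\,d^3\sqrt k\,\log^{5/2}d$.
\end{lemma}

\begin{proof}
The body $\cK$ is invariant under conjugation by $U(d)\times U(d)$. Under this action the traceless matrices split into three inequivalent irreducible subspaces. These are $\cE$, the matrices $Y\otimes I$, and the matrices $I\otimes Y$, with $Y$ traceless. In particular $\cK$ has centroid $0$. Also, $\cK$ lies in the unit ball, and by \cite{gb} it contains the ball of radius $d^{-2}$.

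Let $\cL$ be $\cK\cap-\cK$ or $\cK-\cK$, and take $S$ from (c). It is scalar on each of the three subspaces, and we normalize it to be $1$ on $\cE$. If $\lambda$ and $\lambda'$ are eigenvalues of $S$, the bounds on the radii give
\[
\E\|SG_0\|_\cL\geq c\lambda,\qquad\E\,h_\cL(S^{-1}G_0)\geq cd^{-2}/\lambda'.
\]
By (c), $\lambda/\lambda'\leq Cd^7$. Since $\cE$ has codimension less than $2d^2$, it follows that $\frac12\leq(\det S)^{1/\nu}\leq2$.

By Jensen's inequality, the two expectations in (c) are at least $\E\|G_\cE\|_\cL$ and $\E\,h_\cL(G_\cE)$, respectively. Applying (a) to $S^{-1}\cL$ and then using (c), we get
\[
\frac{c\,\E\,h_\cL(G_\cE)}{\sqrt\nu\,\log\nu}\leq\vrad(\cL)\leq\frac{C\sqrt\nu\,\log\nu}{\E\|G_\cE\|_\cL}.
\]
Use the left inequality for $\cK-\cK$ and the right one for $\cK\cap-\cK$. With (b) and Theorem \ref{thm:dps}, this yields
\[
\E\|G_\cE\|_\cK\leq\frac{C\nu\log^2\nu}{\E\,h_\cK(G_\cE)}\leq C\,d^3\sqrt k\,\log^{5/2}d .
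\]

The other two components of $G_0$ have expected operator norm at most $C$. A positive matrix of the form $Y\otimes I$ or $I\otimes Y$ is separable. So on these two subspaces $\|\cdot\|_\cK$ is at most $d^2$ times the operator norm, and their contribution is at most $Cd^2$.
\end{proof}

\begin{thm}\label{thm:threshold}
Let $\rho$ be the induced state with parameter $s\geq d^2$. As $d\to\infty$, uniformly in $s$ and in $1\leq k\leq d/\log d$,
\[
\Prob(\rho\in\DPS_k)\leq C\sqrt{\frac{s}{kd^2}}+o(1),
\qquad
\Prob(\rho\notin\DPS_k)\leq C\sqrt{\frac{kd^2\log^5d}{s}} .
\]
\end{thm}

\begin{proof}
Put $Y=\rho-d^{-2}I$. Then $\rho\notin\DPS_k$ exactly when $\|Y\|_\cK>1$. The second estimate follows from (d), Lemma \ref{lemma:gauge} and Markov's inequality.

If $\rho\in\DPS_k$, then $\|Y\|_\HS^2\leq h_\cK(Y)$. The function $h_\cK$ is the gauge of the polar body of $\cK$. So (d) and Theorem \ref{thm:dps} give
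\[
\E\,h_\cK(Y)\leq\frac{C}{d\sqrt{ks}} .
\]
On the other hand, $\|Y\|_\HS^2\geq1/(2s)$ with probability tending to one. Indeed, along any subsequence on which $s/d^2$ has a limit in $[1,\infty]$, the spectral distribution of $d\sqrt s\,Y$ converges in probability to a law of variance one. This law is a centered and rescaled Marchenko--Pastur law, or the semicircle law (see \cite[\S 6.2]{as}). Markov's inequality for $h_\cK(Y)$ now gives the first estimate.
\end{proof}

Taking $k=\lceil d^\alpha/\log^6d\rceil$ in the second estimate and $k=\lfloor d^\alpha\log d\rfloor$ in the first, we obtain the remaining statement of the Introduction.

\begin{cor}\label{cor:level}
Let $0<\alpha<1$ and $s=\lceil d^{2+\alpha}\rceil$. With probability tending to one, the least $k$ such that $\rho\notin\DPS_k$ satisfies
\[
\frac{d^\alpha}{\log^6d}\leq k\leq d^\alpha\log d .
\]
\end{cor}

\end{document}
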